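\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\title[Exact decay rates for damped waves in the disk]{From boundary order and periodic orbits to exact decay rates for damped waves in the disk}
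\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the polynomial decay exponent of the damped wave equation in the unit disk, with Dirichlet condition, for every nonzero smooth damping $a\ge0$. Let $k$ be the order to which $a$ vanishes along the whole boundary circle. Let $m$ be the largest order to which the integral of $a$ over a periodic billiard orbit vanishes as the orbit is rotated. The regularized semigroup decays with exponent $\min\{3/(2k),\,1+2/m\}$. When this number is positive, finite and different from $1$, the upper and lower bounds agree up to constants.

In particular, decay is polynomial or faster exactly when $a$ is not flat along the whole boundary. Every smooth damping that is positive at one boundary point gives the rate $t^{-1+\eps}$, where the known rate was $t^{-1/2}$. No symmetry and no inequality between $a$ and its derivatives is assumed.
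\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

When some billiard rays avoid the damping, waves of finite energy have no uniform decay rate. One then asks how fast solutions with one more derivative decay. Most sharp polynomial answers concern tori and product domains, where the trapped rays are parallel. In the disk, rays can be trapped in two ways. They can follow an inscribed polygon, or they can creep along the boundary. The polygons form infinitely many one-parameter families, which accumulate at the boundary.

Two questions arise for a smooth damping in the disk: when is the decay polynomial, and what is its exponent? Here we answer both. We attach to the damping two numbers $k,m\in\{0,1,\dots,\infty\}$, one for each kind of trapping. If $\cA$ is the generator of the damped wave equation, Theorem~\ref{thm:A} gives
\begin{equation}\label{eq:main}
 \lim_{t\to\infty}\frac{\log\|e^{t\cA}\cA^{-1}\|}{\log t}
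 =-\min\Bigl\{\frac3{2k},\ 1+\frac2m\Bigr\}.
\end{equation}
Theorem~\ref{thm:B} is the resolvent estimate behind the upper bound. Theorem~\ref{thm:C} supplies the matching lower bounds.

Two general theorems describe the extremes. Geometric control gives exponential decay \cite{BLR}, and any nonzero smooth damping gives logarithmic decay \cite{Lebeau}. The closest result between them is due to Anantharaman, L\'eautaud and Maci\`a \cite[Theorem~1.2]{ALM}. They prove that the Schr\"odinger equation in the disk is observable from every open set that meets the boundary. By \cite[Theorem~2.3]{AL}, it follows that
\[
 a|_{\partial\DD}\not\equiv0\quad\Longrightarrow\quad
 \|e^{t\cA}\cA^{-1}\|\lesssim t^{-1/2}.
\]
This hypothesis means $k=0$. Formula \eqref{eq:main} shows that the true exponent is then always at least $1$, and identifies it. The formula also covers dampings that vanish on the whole boundary, to which the observability theorem does not apply.

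\subsection{Setting and the two vanishing orders}

Let $\DD\subset\R^2$ be the open unit disk, with polar coordinates $(r,\theta)$, and let $\T=\R/2\pi\Z$. Throughout,
\[
 a\in C^\infty(\overline\DD),\qquad a\ge0,\qquad a\not\equiv0.
\]
We study
\[
 \partial_t^2u-\Delta u+a(x)\partial_tu=0\quad\text{in }\DD,
 \qquad u|_{\partial\DD}=0.
\]
Its generator on $H^1_0(\DD)\times L^2(\DD)$, with the energy norm, is
\[
 \cA(u,v)=(v,\Delta u-av),\qquad
 \mathcal D(\cA)=(H^2\cap H^1_0)\times H^1_0.
\]
The norm $\|e^{t\cA}\cA^{-1}\|$ is the best decay rate for the square root of the energy when the data lie in $\mathcal D(\cA)$. The stationary operator is
\[
 P(s)=-\Delta-s^2+isa,\qquad \mathcal D(P(s))=H^2\cap H^1_0.
\]

Put $e_\omega=(\cos\omega,\sin\omega)$ and $e_\omega^\perp=(-\sin\omega,\cos\omega)$. The integral of $a$ over the chord $\{x\cdot e_\omega=\sigma\}$ is
\begin{equation}\label{eq:X}
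 X(\omega,\sigma)=\int_{|t|\le\sqrt{1-\sigma^2}}
 a(\sigma e_\omega+te_\omega^\perp)\,dt,
 \qquad \omega\in\T,\quad |\sigma|\le1.
\end{equation}
Reflection at the boundary sends the chord $(\omega,\cos\vartheta)$ to $(\omega+2\vartheta,\cos\vartheta)$. The orbit is periodic when $\vartheta=\pi p/q$, with $0<p<q$ coprime. The total damping on this orbit is
\begin{equation}\label{eq:Apq}
 A_{p/q}(\omega)=\sum_{i=0}^{q-1}
 X\Bigl(\omega+\frac{2\pi i}q,\ \cos\frac{\pi p}q\Bigr).
\end{equation}
It is a smooth, nonnegative, $2\pi/q$-periodic function of $\omega$.

\begin{definition}[Boundary order and orbit order]
The \emph{boundary order} $k$ is the least integer $i\ge0$ such that $\partial_r^ia(1,\cdot)\not\equiv0$. If there is none, $k=\infty$. The \emph{orbit order} $m$ is the supremum, over all $p/q$ and all $\omega$, of the order of vanishing of $A_{p/q}$ at $\omega$. We set
\[
 \alpha=\max\Bigl\{\frac{2k}3,\ \frac m{m+2}\Bigr\},
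\]
where the second fraction is $1$ if $m=\infty$.
\end{definition}

Thus $m=0$ means that every periodic orbit meets $\{a>0\}$. A finite $m$ is even, because $A_{p/q}\ge0$.

\subsection{The classification theorem}

\begin{thmx}[Decay rates in the disk]\label{thm:A}
The following hold for $t\ge1$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $\alpha=0$, then $e^{t\cA}$ is exponentially stable.
\item If $0<\alpha<\infty$ and $\alpha\ne1$, then
\[
 ct^{-1/\alpha}\le\|e^{t\cA}\cA^{-1}\|\le Ct^{-1/\alpha}.
\]
\item If $\alpha=1$, that is, $k\le1$ and $m=\infty$, then for every $\eps>0$
\[
 c_\eps t^{-1-\eps}\le\|e^{t\cA}\cA^{-1}\|\le C_\eps t^{-1+\eps}.
\]
If some periodic orbit is disjoint from $\supp a$, the lower bound holds with $\eps=0$.
\item If $\alpha=\infty$, then $\|e^{t\cA}\cA^{-1}\|\ge c_\eps t^{-\eps}$ for every $\eps>0$.
\end{enumerate}
\end{thmx}

Part (a) belongs to the theory of geometric control \cite{BLR} and is included to complete the list.

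\begin{corollary}[Damping that reaches the boundary]\label{cor:touch}
If $a$ or $\partial_ra$ is nonzero at one boundary point, then $\|e^{t\cA}\cA^{-1}\|\le C_\eps t^{-1+\eps}$ for every $\eps>0$. The exponent $1$ is optimal for this class. Some polynomial rate holds if and only if $a$ is not flat at every boundary point.
\end{corollary}

\begin{corollary}[Analytic damping]\label{cor:analytic}
Suppose that $a$ is real-analytic near $\overline\DD$. Then either the decay is exponential, or $\|e^{t\cA}\cA^{-1}\|\asymp t^{-\gamma}$ with
\[
 \gamma\in\Bigl\{\frac3{2i}:i=1,2,\dots\Bigr\}\cup
 \Bigl\{1+\frac1i:i=1,2,\dots\Bigr\}.
\]
Each of these exponents occurs for a polynomial damping.
\end{corollary}

\subsection{The resolvent estimates}

Theorem~\ref{thm:A} follows from two statements about $P(s)$. The first is the main analytic result.

\begin{thmx}[Upper bound]\label{thm:B}
Suppose that $k<\infty$, and let $\beta\ge\alpha$. If $m=\infty$, assume also that $\beta>1$. Then
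\[
 \|P(s)^{-1}\|_{L^2\to L^2}\le Cs^{\beta-1},\qquad s\ge1.
\]
\end{thmx}

\begin{thmx}[Lower bounds]\label{thm:C}
Let $\beta$ be one of the following numbers:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $2k'/3$, where $k'$ is an integer and $0\le k'\le k$;
\item $m'/(m'+2)$, where $m'$ is an integer and $2\le m'\le m$;
\item $1$, provided that some $A_{p/q}$ vanishes on an interval.
\end{enumerate}
Then there is a sequence $s_i\to\infty$ with $s_{i+1}/s_i\to1$ and $\|P(s_i)^{-1}\|\ge cs_i^{\beta-1}$.
\end{thmx}

\subsection{Scope and limitations}

When $\alpha=1$ we determine the exponent but not the subpolynomial factor. When $\alpha=\infty$ we only exclude polynomial rates. Each estimate uses finitely many derivatives of $a$, and we do not try to minimize their number. The proof uses the rotation invariance of the domain. We make no claim about other convex domains or about balls of higher dimension.

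\subsection{Relation to earlier work}

The exponent $1+2/m$ was found by L\'eautaud and Lerner \cite{LL} for dampings that vanish homogeneously, to order $m$, on a flat subtorus. Burq and Zuily \cite{BZ} obtained it on product manifolds.

The rate $t^{-1+\eps}$ appears in the work of Burq and Hitrik \cite{BH} on partially rectangular domains, and of Anantharaman and L\'eautaud \cite{AL} on the torus. Both assume a condition of the type $|\nabla a|\le Ca^{1-\eps}$. As noted in \cite{AL}, this excludes profiles such as $\sin^2(1/x)e^{-1/x}$. Corollary~\ref{cor:touch} needs no such condition.

Sharp rates on the torus for prescribed profiles or shapes are proved in \cite{DK,Sun,Kleinhenz,DKP}. In \cite{Sun,Kleinhenz} the problem is reduced to the average of the damping along closed geodesics, which plays the role of $A_{p/q}$. In the disk, Snyder \cite{Snyder} has recently proved polynomial upper bounds for a different class, namely dampings with a prescribed singular envelope.

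Several of our tools are borrowed. The concentration of Bessel modes at the boundary is a classical obstruction to control \cite{Lagnese}, and Theorem~\ref{thm:C}(a) is its quantitative form. Our treatment of separated frequencies is an argument of Ingham type \cite{Ingham}, as used for plates by Jaffard \cite{Jaffard}. Cutting off along a frequency-dependent level set of the damping goes back to \cite{BH}. The local estimate of Lemma~\ref{lem:ode} is a version of those in \cite{BZ} and \cite[\S2.2]{BG}. A Schr\"odinger dynamics on the circle, attached to each periodic family, is a central feature of \cite{ALM}, where it governs second-microlocal measures. We need a quantitative reduction that retains the term $isa$, and we obtain it from Bessel functions.

\subsection{Strategy and organization}

Let $u$ be a quasimode of $P(s)$, decomposed by angular frequency $n$. The three-term recurrence shows that two Bessel functions of nearby orders can both vanish near $s$ only if $n/s$ is close to one of finitely many numbers $\cos(\pi p/q)$. Elsewhere the relevant orders are separated, and the damping sees each mode on its own. This argument is uniform up to $|n|=s$ and produces the exponent $2k/3$.

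Near $n=s\cos(\pi p/q)$ we write $u$ as a superposition of plane waves plus a small remainder. The boundary condition becomes an exact equation on the circle of directions. We compare the damping with multiplication by $A_{p/q}$, but only as a quadratic form and only up to an additive error. This comparison needs just the Lipschitz continuity of the square root of a smooth nonnegative function. A one-dimensional estimate on the sublevel sets of $A_{p/q}$ absorbs the error and produces the exponent $m/(m+2)$.

Part~\ref{part:upper} proves Theorem~\ref{thm:B}. Part~\ref{part:lower} proves Theorem~\ref{thm:C}, and then Theorem~\ref{thm:A} and its corollaries.

\part{The upper resolvent bound}\label{part:upper}

\section{Preliminaries and standard inputs}

\subsection{Conventions}

Constants may depend on $a$ and on fixed auxiliary parameters, but not on $s$ or on the quasimode. We write $F\lesssim G$ for $F\le CG$, and $F\asymp G$ when $F\lesssim G\lesssim F$. Inner products are linear in the first argument.

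On $\T$ we use the measure $d\omega/2\pi$, so that $\|\sum v_ne^{in\omega}\|^2=\sum|v_n|^2$. On both $\T$ and $\DD$, the symbol $D$ denotes $-i$ times the angular derivative. For $\cG\subset\R$, $\Pi_\cG$ is the projection onto the angular frequencies $n\in\cG\cap\Z$. Functions of $r$ alone are normed in $L^2((0,1),r\,dr)$.

\subsection{Results used without proof}

\begin{lemma}[Resolvent and decay]\label{lem:semigroup}
The semigroup $e^{t\cA}$ is contractive, $i\R$ lies in the resolvent set of $\cA$, and $P(s)$ is invertible for every real $s$. For $\beta>0$,
\[
 \|P(s)^{-1}\|=O(s^{\beta-1})\ \ (s\to\infty)
 \quad\Longleftrightarrow\quad
 \|e^{t\cA}\cA^{-1}\|=O(t^{-1/\beta})\ \ (t\to\infty).
\]
The bound $\|P(s)^{-1}\|=O(s^{-1})$ is equivalent to exponential stability.
\end{lemma}

See \cite[Proposition~2.4 and \S4]{AL}, which rests on \cite{BT}, and on \cite{Huang} for the last sentence. The hypothesis needed there is that $\sqrt a$ annihilates no Dirichlet eigenfunction. It holds because eigenfunctions are analytic in $\DD$.

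Let $J_n$ be the Bessel function of integer order $n$, and let $H_n=H_n^{(1)}$ be the Hankel function. On the positive axis $J_n=\Re H_n$ and $H_n\ne0$. Set
\[
 \Theta(\sigma)=\sqrt{1-\sigma^2}-\sigma\arccos\sigma,
 \qquad\text{so that}\qquad \Theta'(\sigma)=-\arccos\sigma.
\]

\begin{lemma}[Bessel functions \cite{Watson}]\label{lem:bessel}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $J_n(z)=\frac1{2\pi}\int_0^{2\pi}e^{i(nt-z\sin t)}\,dt$. Both $F=J$ and $F=H$ satisfy
\[
 F_{n-1}+F_{n+1}=\frac{2n}zF_n,\qquad F_{n-1}-F_{n+1}=2F_n'.
\]
\item The positive zeros of $J_n$ are simple, exceed $|n|$, and are more than $3$ apart. The first is $n+O(n^{1/3})$ as $n\to\infty$. For each positive zero $j$, the function $e_{n,j}(r)=\sqrt2\,J_n(jr)/J_n'(j)$ has norm one. The functions $(2\pi)^{-1/2}e_{n,j}(r)e^{in\theta}$ form an orthonormal basis of Dirichlet eigenfunctions, with eigenvalues $j^2$.
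\item \textup{(Debye's expansion, \cite[\S8.41]{Watson}.)} There is a real $h\in C^\infty(-1,1)$ such that, as $z\to\infty$,
\[
 H_n(z)=\sqrt{\frac2{\pi z}}\,
 \frac{e^{i(z\Theta(\sigma)-\pi/4)}}{(1-\sigma^2)^{1/4}}
 \Bigl(1+\frac{ih(\sigma)}z+O(z^{-2})\Bigr),\qquad \sigma=\frac nz,
\]
uniformly for $\sigma$ in compact subsets of $(-1,1)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Outgoing resolvent]\label{lem:free}
For $w\in L^2(\DD)$ and $s\ge1$, let
\[
 R_0w(x)=\frac i4\int_\DD H_0(s|x-x'|)w(x')\,dx'.
\]
Then $R_0w\in H^2_{\rm loc}(\R^2)$, $(-\Delta-s^2)R_0w=w$ in $\DD$, and
\[
 \|R_0w\|_{L^2(\DD)}\le Cs^{-1}\|w\|.
\]
For $r'<r$ one has $H_0(s|x-x'|)=\sum_nH_n(sr)J_n(sr')e^{in(\theta-\theta')}$.
\end{lemma}

The bound is the high-energy limiting absorption estimate \cite[Appendix~A]{Agmon}. The series is the addition theorem \cite[\S11.3]{Watson}.

\subsection{Elementary properties of the damping}

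Suppose that $F\ge0$ is $C^2$ on $[x-t_0,x+t_0]$. Then $0\le F(x)+tF'(x)+Ct^2$ for $|t|\le t_0$. Enlarge $C$ so that $t=-F'(x)/2C$ is admissible. This gives Glaeser's inequality \cite{Glaeser},
\begin{equation}\label{eq:glaeser}
 |F'(x)|\le C\sqrt{F(x)},
\end{equation}
with $C$ depending only on $t_0$ and the $C^2$ norm. In particular, each $\sqrt{A_{p/q}}$ is Lipschitz, and $\sqrt a$ is Lipschitz in $\theta$, uniformly in $r$.

If $k<\infty$, Taylor's formula at $r=1$ gives $r_0\in[\frac12,1)$ and a nonempty open arc $I_0\subset\T$ such that
\begin{equation}\label{eq:sector}
 a(r,\theta)\ge c(1-r)^k,\qquad r_0\le r\le1,\quad\theta\in I_0.
\end{equation}
An orbit with a vertex in $I_0$ therefore carries positive damping. The $q$ vertices of a periodic orbit are equally spaced. Hence, when $k<\infty$,
\begin{equation}\label{eq:Anonzero}
 A_{p/q}\not\equiv0\ \text{ for all }p/q,\qquad
 A_{p/q}>0\ \text{ if }q>2\pi/|I_0|.
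\end{equation}

\subsection{Quasimodes}

Let $s\ge1$ and $0<\delta\le1$. A \emph{$\delta$-quasimode} is a function $u\in H^2\cap H^1_0$ with
\[
 \|u\|=1,\qquad \|P(s)u\|\le s\delta^2.
\]
We always write
\[
 w=(-\Delta-s^2)u=P(s)u-isau,\qquad \eta=\delta+s^{-1/2}.
\]
The imaginary part of $\langle P(s)u,u\rangle$ gives the first of the following bounds, and the other two follow from it:
\begin{equation}\label{eq:apriori}
 \|\sqrt a\,u\|\le\delta,\qquad \|w\|\le Cs\delta,\qquad
 |\langle w,F\rangle|\le2s\delta\,\|(\sqrt a+\eta)F\|
 \quad(F\in L^2(\DD)).
\end{equation}

\section{Isolated Bessel modes}\label{sec:isolated}

In this section $k<\infty$. We show that a sufficiently good quasimode must have substantial mass near finitely many periodic families. With $r_0$ as in \eqref{eq:sector}, put
\[
 b(r)=(1-r)^{k/2}\,\mathbf 1_{[r_0,1]}(r).
\]

\begin{lemma}[Mass near the boundary]\label{lem:mass}
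For every $n$ and every large zero $j$ of $J_n$, we have $\|be_{n,j}\|\ge cj^{-k/3}$. If $0<\kappa<1$ and $|n|\le(1-\kappa)j$, then $\|be_{n,j}\|\ge c_\kappa$.
\end{lemma}

\begin{proof}
The function $y=\sqrt r\,e_{n,j}$ satisfies
\begin{equation}\label{eq:radial}
 y''+Vy=0,\qquad V=j^2-\frac{n^2-\frac14}{r^2},\qquad
 \int_0^1y^2\,dr=1,
\end{equation}
with $y(1)=0$ and $y'(1)^2=2j^2$. Since $|n|<j$, we have $V(1)>0$ and $|V|+|V'|\le Cj^2$ on $[\frac12,1]$. The function $F=y'^2+Vy^2$ has derivative $V'y^2$. Hence $F\le Cj^2$ on $[\frac12,1]$.

Let $\zeta$ be smooth, equal to $0$ for $r\le r_0$ and to $1$ near $r=1$. Integration by parts gives
\[
 2j^2=\int_0^1(\zeta F)'\,dr
 =\int_0^1\bigl(2\zeta'V+\zeta V'+\tfrac12\zeta'''\bigr)y^2\,dr.
\]
Thus $\int_{r_0}^1y^2\ge c_1>0$. If $d$ is such that $\int_{1-d}^1y^2\le c_1/2$, it follows that $\|be_{n,j}\|^2\ge c_1d^k/2$. It remains to choose $d$.

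If $|n|\le(1-\kappa)j$, then $V\ge c_\kappa j^2$ on $[1-\kappa/2,1]$. There $y^2\le F/V\le C_\kappa$, so $d$ can be taken to depend only on $\kappa$.

In general, $V\ge-Cj^2d$ on $[1-d,1]$. Let $L$ be the maximum of $|y'|$ on this interval. Then $|y|\le dL$ there, and $L^2\le Cj^2+Cj^2d^3L^2$. Take $d=cj^{-2/3}$ with $c$ small. Then $L\le Cj$ and $\int_{1-d}^1y^2\le Cj^2d^3\le c_1/2$.
\end{proof}

Fix $\chi\in C_c^\infty(I_0)$ with mean value $\hat\chi(0)=1$. Choose an integer $q_0\ge2$ such that
\begin{equation}\label{eq:q0}
 \sum_{|l|>q_0}(1+|l|)^{k+1}|\hat\chi(l)|\le\frac12,
\end{equation}
and let
\[
 \cR=\{\cos(\pi p/q):0<p<q\le q_0\}.
\]
For $0<\tau\le1$, let $\cN_\tau$ be the set of integers $n$ such that $J_n$ has a zero in $[s-\tau,s+\tau]$. For large $s$ this zero is unique, and we call it $j_n$. An element of $\cN_\tau$ is \emph{isolated} if no other element lies within distance $q_0$ of it.

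\begin{lemma}[Spacing of zeros]\label{lem:spacing}
There is $C_1$ such that, for large $s$ and all $0<\tau\le1$, every non-isolated $n\in\cN_\tau$ satisfies
\[
 \dist(n,s\cR)\le C_1(s\tau+1).
\]
\end{lemma}

\begin{proof}
Suppose that $n,n+l\in\cN_\tau$ with $1\le l\le q_0$. Put $j=j_n$ and $\mu=J_{n+1}(j)=-J_n'(j)\ne0$. Since $|n|\le s+1$, the coefficients $2(n+i)/j$ of the recurrence equal $2n/s+O(1/s)$ for bounded $i$. Starting from $J_n(j)=0$, we obtain
\[
 J_{n+i}(j)=\mu\bigl(U_{i-1}(n/s)+O(1/s)\bigr),\qquad 1\le i\le l+1,
\]
where $U_{i-1}(\cos\vartheta)=\sin(i\vartheta)/\sin\vartheta$ is the Chebyshev polynomial. In particular, $|J_{n+l}(j)|+|J'_{n+l}(j)|\le C|\mu|$.

Bessel's equation of order $n+l$, in monic form, has bounded coefficients on $[s-1,s+1]$. By Gronwall's inequality, $|J'_{n+l}|\le C|\mu|$ on that interval. The function $J_{n+l}$ vanishes within $2\tau$ of $j$, so
\[
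 |U_{l-1}(n/s)|\le C(\tau+1/s).
\]
The zeros of $U_{l-1}$ are simple and belong to $\cR$. Hence $|U_{l-1}(x)|\ge c\dist(x,\cR)$ for $|x|\le2$. This proves the claim for $n$, and therefore also for $n+l$.
\end{proof}

\begin{proposition}[Localization near the periodic families]\label{prop:localize}
There is $R\ge1$, depending only on $a$, with the following property. Along any sequence of $\delta$-quasimodes with $s\to\infty$ and $\delta=o(s^{-k/3})$, eventually
\[
 \|\Pi_{\{n\,:\,\dist(n,s\cR)>Rs\eta\}}u\|\le\frac12.
\]
\end{proposition}

\begin{proof}
\emph{A weighted estimate.} Let
\[
 u_\tau=(2\pi)^{-1/2}\sum_{n\in\cN_\tau}c_ne_{n,j_n}(r)e^{in\theta}
\]
be the spectral projection of $u$ onto $|\sqrt{-\Delta}-s|\le\tau$. By \eqref{eq:apriori} and \eqref{eq:sector},
\begin{equation}\label{eq:utau}
 \|u-u_\tau\|\le\frac{\|w\|}{s\tau}\le\frac{C\delta}\tau,
 \qquad \|b\chi u_\tau\|\le\frac{C\delta}\tau.
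\end{equation}
Set $x_n=|c_n|\,\|be_{n,j_n}\|$ for $n\in\cN_\tau$ and $x_n=0$ otherwise. Then $\|x\|_{\ell^2}\le1$. Let $z_n$ be the norm of the $n$th angular component of $b\chi u_\tau$. If $n$ is isolated, the convolution formula for this component gives
\[
 x_n\le z_n+\sum_{|l|>q_0}|\hat\chi(l)|\,x_{n-l}.
\]

Let $\cG\subset\Z$ be a nonempty set at distance at least $d\ge1$ from all non-isolated elements of $\cN_\tau$. The weight $\varpi_n=(1+\dist(n,\cG))^{-k-1}$ satisfies $\varpi_n\le(1+|l|)^{k+1}\varpi_{n-l}$. It is at most $d^{-k-1}$ at non-isolated elements. Thus, for every $n\in\Z$,
\[
 \varpi_nx_n\le z_n+d^{-k-1}x_n
 +\sum_{|l|>q_0}(1+|l|)^{k+1}|\hat\chi(l)|\,\varpi_{n-l}x_{n-l}.
\]
Take $\ell^2$ norms and absorb the last term using \eqref{eq:q0}. We obtain
\begin{equation}\label{eq:ingham}
 \Bigl(\sum_{n\in\cG}x_n^2\Bigr)^{1/2}
 \le C\Bigl(\frac\delta\tau+d^{-k-1}\Bigr).
\end{equation}

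\emph{Glancing frequencies.} Choose $\kappa>0$ with $\cR\subset[-1+3\kappa,1-3\kappa]$. Fix $\tau\le1$ with $C_1\tau\le\kappa/2$, and take $\cG=\{|n|>(1-\kappa)s\}$. By Lemma~\ref{lem:spacing} we may use $d=\kappa s$. Lemma~\ref{lem:mass}, \eqref{eq:utau} and \eqref{eq:ingham} give
\[
 \|\Pi_\cG u\|\le Cs^{k/3}(\delta+s^{-k-1})\longrightarrow0.
\]

\emph{The other frequencies.} Now take $\tau=L\eta$, with $L$ a large constant. Then $\tau\le1$ eventually. Put $R=C_1L+C_1+1$ and
\[
 \cG=\{|n|\le(1-\kappa)s:\ \dist(n,s\cR)>Rs\eta\}.
\]
By Lemma~\ref{lem:spacing} we may use $d=s\eta\ge\sqrt s$. The second bound of Lemma~\ref{lem:mass} applies with $\kappa/2$. Hence $\|\Pi_\cG u\|\le C(L^{-1}+s^{-1/2})$, with $C$ independent of $L$. Choose $L=4C$.
\end{proof}

\section{Reduction to the circle of directions}\label{sec:circle}

Define
\[
 \psi_n(x)=\sqrt s\,J_n(sr)e^{in\theta}
 =\frac{\sqrt s}{2\pi}\int_0^{2\pi}e^{isx\cdot e_\omega^\perp}e^{in\omega}\,d\omega.
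\]
These functions solve $(\Delta+s^2)\psi_n=0$ and are orthogonal in $L^2(\DD)$. For a trigonometric polynomial $v=\sum v_ne^{in\omega}$, put $Tv=\sum v_n\psi_n$. In this section we express the damping and the boundary condition in terms of $v$. The number $k$ may be infinite here.

\subsection{The damping form}

Let $\hat X(l,\sigma)$ be the $l$th Fourier coefficient of $X(\cdot,\sigma)$.

\begin{lemma}[Matrix elements]\label{lem:matrix}
Fix $0<\kappa<1$. If $|n|,|n+l|\le(1-\kappa)s$, then
\[
 \langle a\psi_n,\psi_{n+l}\rangle
 =\hat X(l,n/s)+O\bigl(s^{-1}(1+|l|)^{-2}\bigr).
\]
In particular, taking $a=1$, we have $\|\psi_n\|^2=2\sqrt{1-n^2/s^2}+O(1/s)$.
\end{lemma}

\begin{proof}
Extend $a$ smoothly to $\R^2$. The integral $\int_{-1}^1a(\sigma e_\omega+\varrho t e_\omega^\perp)\,dt$ is smooth and even in $\varrho$, so it is a smooth function of $(\omega,\sigma,\varrho^2)$. Taking $\varrho=\sqrt{1-\sigma^2}$ gives
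\[
 \hat X(l,\sigma)=\sqrt{1-\sigma^2}\,F_l(\sigma),
\]
where $F_l\in C^\infty([-1,1])$ and each derivative of $F_l$ is $O((1+|l|)^{-3})$. Also $\hat X(l,-\sigma)=(-1)^l\hat X(l,\sigma)$, because $X(\omega+\pi,-\sigma)=X(\omega,\sigma)$.

Insert the integral formulas for $\psi_n$ and $\psi_{n+l}$, and write the two angles as $\omega\pm t$. This substitution preserves Haar measure on $\T^2$, and $e^\perp_{\omega+t}-e^\perp_{\omega-t}=-2\sin t\,e_\omega$. With $\nu=2n+l$ we find
\begin{equation}\label{eq:matrix-integral}
 \langle a\psi_n,\psi_{n+l}\rangle
 =\frac s{2\pi}\int_{-1}^1\int_0^{2\pi}
 \hat X(l,\sigma)\,e^{i(\nu t-2s\sigma\sin t)}\,dt\,d\sigma.
\end{equation}
Put $\sigma_*=\nu/2s$, so that $|\sigma_*|\le1-\kappa$. Split the integral with an even cutoff $\zeta\in C_c^\infty(-1,1)$ equal to $1$ for $|\sigma|\le1-\kappa/2$.

In the part containing $\zeta$, apply stationary phase in $(t,\sigma)$ with large parameter $2s$. The phase is locally $\sigma_*t-\sigma\sin t$. Its critical points are $(0,\sigma_*)$ and $(\pi,-\sigma_*)$. At both, the Hessian has determinant $-1$ and signature $0$. This part therefore equals
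\[
 \tfrac12\hat X(l,\sigma_*)+\tfrac12(-1)^l\hat X(l,-\sigma_*)
 =\hat X(l,\sigma_*),
\]
up to $O(s^{-1}(1+|l|)^{-3})$.

In the part containing $1-\zeta$, parity lets us take $\sigma\ge1-\kappa/2$. Stationary phase in $t$ alone writes the inner integral as
\[
 s^{-1/2}\sum_\pm c_\pm(\sigma)e^{\pm is\phi(\sigma)}+O(s^{-2}),
 \qquad \phi(\sigma)=2\sigma\Theta(\sigma_*/\sigma).
\]
Here $c_\pm$ and their derivatives are bounded uniformly in $s$ and $\sigma_*$, and $\phi'=2(1-\sigma_*^2/\sigma^2)^{1/2}\ge c$. We are left with integrals $\int(1-\sigma)^{1/2}F(\sigma)e^{\pm is\phi}\,d\sigma$, where $F$ is smooth and vanishes for $\sigma\le1-\kappa/2$. Integrate by parts once, and then once more on the set $1-\sigma\ge1/s$. This shows that such an integral is $O(s^{-3/2}\|F\|_{C^2})$. The second part of \eqref{eq:matrix-integral} is thus $O(s^{-1}(1+|l|)^{-3})$.

Finally, $\sigma_*-n/s=l/2s$, so $\sigma_*$ can be replaced by $n/s$ within the stated error.
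\end{proof}

\begin{proposition}[Comparison of forms]\label{prop:forms}
Fix $\sigma_0\in(-1,1)$ and $R'\ge1$. Let $\eta\ge s^{-1/2}$ be sufficiently small. If $v$ has its frequencies in $|n-s\sigma_0|\le R's\eta$, then
\[
 \|Tv\|\asymp\|v\|,\qquad
 \|(\sqrt a+\eta)Tv\|\asymp\bigl\|\bigl(\sqrt{X(\cdot,\sigma_0)}+\eta\bigr)v\bigr\|.
\]
\end{proposition}

\begin{proof}
The first statement follows from the formula for $\|\psi_n\|$. Write $X_0=X(\cdot,\sigma_0)$ and $X_1=\partial_\sigma X(\cdot,\sigma_0)$. In Lemma~\ref{lem:matrix}, expand $\hat X(l,n/s)$ to first order at $\sigma_0$. Since $1/s\le\eta^2$, all remainders are $O(\eta^2(1+|l|)^{-2})$. Schur's test gives
\[
 \|\sqrt a\,Tv\|^2=\langle X_0v,v\rangle
 +\langle X_1(s^{-1}D-\sigma_0)v,v\rangle+O(\eta^2)\|v\|^2.
\]
The function $X$ is smooth and nonnegative near $\sigma=\sigma_0$, so $|X_1|\le C\sqrt{X_0}$ by \eqref{eq:glaeser}. The middle term is therefore at most
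\[
 C\eta\|v\|\,\|\sqrt{X_0}\,v\|\le\tfrac12\|\sqrt{X_0}\,v\|^2+C\eta^2\|v\|^2
\]
in absolute value. Both inequalities in the second statement follow.
\end{proof}

\subsection{The boundary condition}

Define
\[
 S_n=-\overline{H_n(s)}/H_n(s),\qquad\text{so that}\qquad
 1-S_n=2J_n(s)/H_n(s).
\]
By Debye's expansion, uniformly for $n/s$ in compact subsets of $(-1,1)$,
\begin{equation}\label{eq:Sn}
 S_n=\exp\Bigl(-i\Bigl[2s\Theta(n/s)+\frac\pi2+\frac{2h(n/s)}s\Bigr]\Bigr)+O(s^{-2}).
\end{equation}

\begin{lemma}[The equation on the circle]\label{lem:scattering}
Let $u\in H^2\cap H^1_0$ and $w=(-\Delta-s^2)u$. The $n$th angular component of $u-R_0w$ in $\DD$ has the form $v_n\psi_n$, and
\begin{equation}\label{eq:scattering}
 (1-S_n)v_n=\frac1{2is}\langle w,\psi_n\rangle.
\end{equation}
\end{lemma}

\begin{proof}
Each angular component of $u-R_0w$ solves the Helmholtz equation in $\DD$ and is regular at the origin. It is therefore a multiple of $\psi_n$. By Lemma~\ref{lem:free}, the $n$th component of $R_0w$ for $r>1$ is
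\[
 \tfrac i4s^{-1/2}\langle w,\psi_n\rangle H_n(sr)e^{in\theta}.
\]
By continuity the same holds at $r=1$. The Dirichlet condition now reads
\[
 v_n\sqrt s\,J_n(s)+\tfrac i4s^{-1/2}\langle w,\psi_n\rangle H_n(s)=0,
\]
which is \eqref{eq:scattering}.
\end{proof}

\subsection{Weighted frequency localization}

Fix a real $\rho\in C_c^\infty(-1,1)$ with $\int\rho^2=1$. Given $c_0>0$, put
\[
 W=c_0/\eta,\qquad \rho_y(n)=\rho\bigl((n-y)/W\bigr),\qquad y\in\R.
\]

\begin{lemma}[Localization in weighted norms]\label{lem:weights}
Let $B\ge\eta$ be a bounded function on $\T$ or on $\DD$, Lipschitz in the angular variable with constant $C_2$. Then, for either sign,
\[
 \int_\R\|B^{\pm1}\rho_y(D)F\|^2\,\frac{dy}W\le C\|B^{\pm1}F\|^2,
\]
where $C$ depends only on $\rho$, $c_0$ and $C_2$.
\end{lemma}

\begin{proof}
Write $\rho(x)=\int\check\rho(t)e^{itx}\,dt$, so that
\[
 \rho_y(D)=\int\check\rho(t)e^{-ity/W}e^{itD/W}\,dt.
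\]
By Plancherel's theorem in $y/W$, the left side of the claim equals
\[
 2\pi\int|\check\rho(t)|^2\,\|B^{\pm1}e^{itD/W}F\|^2\,dt.
\]
The operator $e^{itD/W}$ is rotation by $t/W$. This rotation changes $B$ by a factor of at most $1+C_2|t|/(W\eta)=1+C_2|t|/c_0$. Since $\check\rho$ decays rapidly, the claim follows.
\end{proof}

\section{The periodic families: proof of Theorem~\ref{thm:B}}\label{sec:resonant}

\subsection{A one-dimensional estimate}

In this subsection $Q$ is any real monic quadratic polynomial. The constants do not depend on $Q$.

\begin{lemma}[Control from the ends of an interval]\label{lem:ode}
Let $I$ be an interval of length $\ell$, and let $0<\vartheta\le\frac14$. Let $I'\subset I$ be the set of points within $\vartheta\ell$ of an endpoint. For $v\in H^2(I)$,
\[
 \|v\|_{L^2(I)}\le C\vartheta^{-2}\|v\|_{L^2(I')}+C\ell^2\|Q(D)v\|_{L^2(I)}.
\]
\end{lemma}

\begin{proof}
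After multiplying $v$ by a character and rescaling, we may assume that $I=(0,1)$ and $Q(D)=-\partial^2-\mu$ with $\mu\in\R$. This operator has a fundamental solution $G$ with $|G|+|G'|\le C$ on $[-1,1]$, uniformly in $\mu$. For $\mu\ge-1$ take $G=-\mathbf 1_{x>0}\sin(\sqrt\mu\,x)/\sqrt\mu$. For $\mu<-1$ take $G=e^{-\sqrt{-\mu}|x|}/(2\sqrt{-\mu})$.

Let $\zeta\in C_c^\infty(I)$ equal $1$ on $I\setminus I'$, with $|\zeta^{(i)}|\le C\vartheta^{-i}$ for $i\le2$. Since $\zeta v$ has compact support,
\[
 \zeta v=G*\bigl(\zeta Q(D)v+\zeta''v\bigr)-2G'*(\zeta'v).
\]
The estimate follows.
\end{proof}

\begin{proposition}[Estimate on the circle]\label{prop:circle}
Let $A\in C^\infty(\T)$ be nonnegative and not identically zero. Choose $\lambda,\Lambda_1,\Lambda_2$ in one of two ways.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If all zeros of $A$ have order at most $m<\infty$, let
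\[
 \lambda=s^{-m/(2m+4)},\qquad\Lambda_1=\Lambda_2=\lambda^{-1}.
\]
\item In general, fix $0<\eps<\frac12$ and let
\[
 \lambda=s^{-1/2+\eps},\qquad\Lambda_1=s^{1/2-\eps/2},\qquad\Lambda_2=s^{1/2+\eps}.
\]
\end{enumerate}
Let $s$ be large, $0<\eta\le\lambda$, and $B=\sqrt A+\eta$. Then every $v\in H^2(\T)$ satisfies
\[
 \|v\|\le C\Lambda_1\|Bv\|+C\Lambda_2\,s^{-1}\|B^{-1}Q(D)v\|.
\]
\end{proposition}

\begin{proof}
If $A$ has no zero, then $B\ge c$ and there is nothing to prove. Otherwise $m\ge2$ in case (i), and $\lambda\to0$ in both cases. So we may assume $2\lambda^2<\max A$. Each component $I$ of $\{A<2\lambda^2\}$ is then a proper arc, and $A=2\lambda^2$ at its endpoints. Let $\ell_I$ be its length.

Let $N\ge2$. Taylor's formula and the equivalence of norms on polynomials of degree less than $N$ show that, on every interval of length $d$,
\[
 \sup|A'|\le C_N\bigl(d^{-1}\sup A+d^{N-1}\bigr).
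\]
Apply this to the subintervals of $I$ of length $d=\min\{\ell_I,\lambda^{2/N}\}$. We get $|A'|\le C\lambda^2/d$ on $I$. Hence $A\ge\lambda^2$ at the points of $I$ within distance $cd$ of an endpoint.

Thus $B\ge\lambda$ on these end pieces, while $B\le3\lambda$ on all of $I$. Lemma~\ref{lem:ode}, with $\vartheta=cd/\ell_I$, gives
\begin{equation}\label{eq:component}
 \|v\|_{L^2(I)}\le C\Bigl(\frac{\ell_I}d\Bigr)^2\lambda^{-1}\|Bv\|_{L^2(I)}
 +C\ell_I^2\lambda\,\|B^{-1}Q(D)v\|_{L^2(I)}.
\end{equation}

In case (i), $A$ has finitely many zeros and $A\ge c\dist(\cdot,A^{-1}(0))^m$. So $\ell_I\le C\lambda^{2/m}$. Take $N=m$. Then $\ell_I/d\le C$ and
\[
 s\ell_I^2\lambda\le Cs\lambda^{(2m+4)/m}\lambda^{-1}=C\lambda^{-1}.
\]
In case (ii), take $N\ge4/\eps$. Since $\ell_I\le2\pi$, we have $\ell_I/d\le Cs^{\eps/4}$ and $s\ell_I^2\lambda\le Cs^{1/2+\eps}$.

In both cases the coefficients in \eqref{eq:component} are at most $C\Lambda_1$ and $C\Lambda_2/s$. Square and sum over the disjoint arcs $I$. Outside these arcs we have $|v|\le\lambda^{-1}B|v|\le\Lambda_1B|v|$.
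\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

The norm $\|P(s)^{-1}\|$ is finite and continuous in $s$. If the theorem fails, there is therefore a sequence of $\delta$-quasimodes with
\[
 s\to\infty,\qquad\delta=o(s^{-\beta/2}).
\]
In particular $\eta\to0$. Since $\beta\ge2k/3$, Proposition~\ref{prop:localize} applies. The set $\cR$ is finite, so we reach a contradiction once we prove, for each $\sigma_0\in\cR$, that
\begin{equation}\label{eq:goal}
 \|\Pi_Zu\|\longrightarrow0,\qquad Z=\{x\in\R:|x-s\sigma_0|\le Rs\eta\}.
\end{equation}

Write $\sigma_0=\cos(\pi p/q)$ with $p,q$ coprime, and put
\[
 A=A_{p/q},\qquad B=\sqrt A+\eta,\qquad
 B_0=\sqrt{X(\cdot,\sigma_0)}+\eta.
\]
Then $\eta\le B_0\le B\le C$, and $A\not\equiv0$ by \eqref{eq:Anonzero}. We use case (i) of Proposition~\ref{prop:circle} if $m<\infty$. If $m=\infty$, we use case (ii) with $1+2\eps\le\beta$. In both cases $1\le\Lambda_1\le\Lambda_2$, eventually $\eta\le\lambda$, and
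\begin{equation}\label{eq:small}
 \Lambda_1\eta+\Lambda_2(\delta+s^{-1})\longrightarrow0.
\end{equation}

\emph{Step 1: blocks on which the phase varies little.}
Let $Y$ and $Z'$ be the intervals centered at $s\sigma_0$ with radii $(R+1)s\eta$ and $(R+2)s\eta$. On $Z'$ define
\[
 \Phi(x)=2s\Theta(x/s)+\frac\pi2+\frac{2h(\sigma_0)}s,\qquad
 \Psi(x)=\Phi(x)+\frac{2\pi p}qx.
\]
By \eqref{eq:Sn},
\begin{equation}\label{eq:SPhi}
 S_n=e^{-i\Phi(n)}+O(\eta/s),\qquad n\in Z'.
\end{equation}
We have $\Psi'(x)=2(\pi p/q-\arccos(x/s))$. With $\gamma=1/\sin(\pi p/q)$, it follows that on $Z'$
\begin{equation}\label{eq:Psi}
 |\Psi'|\le C_3\eta,\qquad \Psi''=\frac{2\gamma}s\bigl(1+O(\eta)\bigr).
\end{equation}

Fix $c_0\le1$ with $C_3c_0\le\pi/(2q)$, and let $W=c_0/\eta$. Since $s\eta^2\ge1$, we have $W\le s\eta$. So for $y\in Y$ the block $[y-W,y+W]$ lies in $Z'$. For a family $(F_y)_{y\in Y}$ write
\[
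 \|F_y\|_Y^2=\int_Y\|F_y\|^2\,\frac{dy}W.
\]
Note that $\int_Y\rho_y(n)^2\,dy/W=1$ for every $n\in Z$.

\emph{Step 2: weighted bounds on the blocks.}
Let $v=\sum_{n\in Z'}v_ne^{in\omega}$, with $v_n$ from Lemma~\ref{lem:scattering}, and put $v^y=\rho_y(D)v$. Then $Tv^y=\rho_y(D)(u-R_0w)$ for $y\in Y$. Lemma~\ref{lem:free} and \eqref{eq:apriori} give
\[
 \|R_0w\|_{L^2(\DD)}\le C\delta,\qquad
 \|(\sqrt a+\eta)(u-R_0w)\|\le C\eta.
\]
Apply Lemma~\ref{lem:weights} on $\DD$ with the weight $\sqrt a+\eta$, and then Proposition~\ref{prop:forms}. We obtain
\begin{equation}\label{eq:vbound}
 \|v^y\|_Y\le C,\qquad \|B_0v^y\|_Y\le C\eta,\qquad
 \|\Pi_Zu\|\le C\|v^y\|_Y+C\delta.
\end{equation}

Let $G=\sum_{n\in Z'}(1-S_n)v_ne^{in\omega}$. If $\varphi$ has its frequencies in $Z'$, then \eqref{eq:scattering}, \eqref{eq:apriori} and Proposition~\ref{prop:forms} give
\[
 |\langle G,\varphi\rangle|=\frac1{2s}|\langle w,T\varphi\rangle|
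 \le C\delta\|B_0\varphi\|\le C\delta\|B\varphi\|.
\]
By the Riesz representation theorem, $G=\Pi_{Z'}(Bg)$ for some $g\in L^2(\T)$ with $\|g\|\le C\delta$. For $y\in Y$ we then have $\rho_y(D)G=\rho_y(D)(Bg)$. Lemma~\ref{lem:weights} gives $\|B^{-1}\rho_y(D)G\|_Y\le C\delta$.

Put $G^y=(1-e^{-i\Phi(D)})v^y$. Using \eqref{eq:SPhi} and $B\ge\eta$, we conclude that
\begin{equation}\label{eq:Gbound}
 \|B^{-1}G^y\|_Y\le C(\delta+s^{-1}).
\end{equation}

\emph{Step 3: a second-order equation on each block.}
Fix $y\in Y$. Choose $\nu\in\Z$ with $|\Psi(y)-2\pi\nu/q|\le\pi/q$, and let $\Psi_y=\Psi-2\pi\nu/q$. By the choice of $c_0$, on the block
\[
 |\Psi_y|\le\frac{3\pi}{2q},\qquad
 e^{-i\Phi(n)}=\exp\Bigl(-i\Psi_y(n)+\frac{2\pi i}q(pn-\nu)\Bigr).
\]
If $pn\not\equiv\nu\pmod q$, this phase is at distance at least $\pi/(2q)$ from $2\pi\Z$. For such $n$,
\begin{equation}\label{eq:offclass}
 |1-e^{-i\Phi(n)}|\ge c.
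\end{equation}

We claim that there is a real monic quadratic $Q$ such that, on the block,
\begin{equation}\label{eq:quadratic}
 \Psi_y=\frac\gamma s\,Q\cdot\bigl(1+O(\eta)\bigr).
\end{equation}
To see this, extend $\Psi_y$ from the block to a $C^2$ function on $\R$ whose second derivative is constant on each side of the block. The formula for $\Psi''$ in \eqref{eq:Psi} then holds on $\R$. If the extension has two zeros $x_1<x_2$, then
\[
 \Psi_y(x)=\tfrac12\Psi_y''(\xi)(x-x_1)(x-x_2)
\]
for some $\xi$ depending on $x$. Otherwise the extension is nonnegative. At its minimum point $x_0$, Taylor's formula gives $\Psi_y(x)=\Psi_y(x_0)+\frac12\Psi_y''(\xi)(x-x_0)^2$, a sum of two nonnegative terms. In both cases \eqref{eq:quadratic} follows.

Now let $n$ be in the block with $pn\equiv\nu\pmod q$. Then $1-e^{-i\Phi(n)}=1-e^{-i\Psi_y(n)}$, and $|\Psi_y(n)|\le3\pi/4$ because $q\ge2$. Together with \eqref{eq:quadratic}, this gives
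\[
 1-e^{-i\Phi(n)}=\frac{i\gamma}sQ(n)(1+\epsilon_n),\qquad
 |\epsilon_n|\le C\bigl(\eta+|1-e^{-i\Phi(n)}|\bigr).
\]
Define
\[
 \tilde v=\sum_{pn\equiv\nu}(1+\epsilon_n)\rho_y(n)v_ne^{in\omega},
\]
and let $\Pi$ be the projection onto the residue class $pn\equiv\nu\pmod q$. By \eqref{eq:offclass} and the bound on $\epsilon_n$,
\begin{equation}\label{eq:tildev}
 Q(D)\tilde v=\frac s{i\gamma}\Pi G^y,\qquad
 \|\tilde v-v^y\|\le C\bigl(\eta\|v^y\|+\|G^y\|\bigr).
\end{equation}
The last expression is at most $C(\|B_0v^y\|+\|B^{-1}G^y\|)$.

\emph{Step 4: conclusion.}
The function $B$ is $2\pi/q$-periodic, so multiplication by $B^{-1}$ commutes with $\Pi$. Hence
\[
 s^{-1}\|B^{-1}Q(D)\tilde v\|\le C\|B^{-1}G^y\|.
\]
The frequencies of $\tilde v$ lie in one class modulo $q$, so $|\tilde v|$ is also $2\pi/q$-periodic. By \eqref{eq:Apq}, $\|\sqrt A\,\tilde v\|^2=q\|\sqrt{X(\cdot,\sigma_0)}\,\tilde v\|^2$. Therefore
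\[
 \|B\tilde v\|\le C\|B_0\tilde v\|\le C\bigl(\|B_0v^y\|+\|B^{-1}G^y\|\bigr).
\]
Apply Proposition~\ref{prop:circle} to $\tilde v$ and use \eqref{eq:tildev} once more. Uniformly in $y\in Y$,
\[
 \|v^y\|\le C\Lambda_1\|B_0v^y\|+C\Lambda_2\|B^{-1}G^y\|.
\]
Square and integrate in $y$. By \eqref{eq:vbound}, \eqref{eq:Gbound} and \eqref{eq:small}, $\|v^y\|_Y\to0$. The last bound in \eqref{eq:vbound} now gives \eqref{eq:goal}. \qed

\part{Sharpness and decay}\label{part:lower}

\section{Weakly damped modes: proof of Theorem~\ref{thm:C}}

\subsection{A criterion}

The next lemma is a fixed-frequency form of one implication in \cite[Proposition~2.4]{AL}.

\begin{lemma}[Test functions]\label{lem:test}
Let $0\ne u\in H^2\cap H^1_0$ satisfy
\[
 \|(\Delta+s^2)u\|\le s\delta^2\|u\|,\qquad\|\sqrt a\,u\|\le\delta\|u\|.
\]
Then $\|P(s)^{-1}\|\ge1/(4s\delta^2)$.
\end{lemma}

\begin{proof}
Normalize $\|u\|=1$. Put $M=\|P(s)^{-1}\|$ and $z=(P(s)^*)^{-1}u$. Then $\|z\|\le M$, and the imaginary part of $\langle P(s)^*z,z\rangle$ gives $s\|\sqrt a\,z\|^2\le M$. Hence
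\[
 1=\langle P(s)u,z\rangle\le s\delta^2M+(s\delta^2M)^{1/2},
\]
which forces $s\delta^2M\ge\frac14$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}(a)}

Let $s$ be the first positive zero of $J_n$, where $n\to\infty$. Let $u=e_{n,s}(r)e^{in\theta}$, and let $y$ be as in \eqref{eq:radial}. Put $t=1-r$. Since $s=n+O(n^{1/3})$ and $r^{-2}\ge1+2t$,
\[
 V\le Cn^{4/3}-n^2t.
\]
For an integer $N\ge1$, multiply \eqref{eq:radial} by $t^{2N}y$ and integrate. This gives
\[
 0\le\int_0^1|(t^Ny)'|^2\,dr=\int_0^1Vt^{2N}y^2\,dr+N^2\int_0^1t^{2N-2}y^2\,dr.
\]
Define $x>0$ by $x^{2N+1}=\int_0^1t^{2N+1}y^2\,dr$. H\"older's inequality for the probability measure $y^2\,dr$ yields
\[
 n^2x^3\le Cn^{4/3}x^2+N^2,
\]
so $x\le C_Nn^{-2/3}$.

By Taylor's formula, $a\le Ct^{k'}$. Taking $2N+1\ge k'$, we obtain $\|\sqrt a\,u\|\le Cs^{-k'/3}\|u\|$. Also $(\Delta+s^2)u=0$. Lemma~\ref{lem:test} gives the claim. \qed

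\subsection{Proof of Theorem~\ref{thm:C}(b) and (c)}

In case (b), choose $p/q$ and $\omega_0$ such that $A=A_{p/q}$ vanishes to order at least $m'$ at $\omega_0$. In case (c), choose $p/q$ such that $A=A_{p/q}$ vanishes on an interval. Put $\sigma_0=\cos(\pi p/q)$ and $\delta=s^{-\beta/2}\ge s^{-1/2}$. Let $s\to\infty$ along the arithmetic progression
\[
 2s\sin(\pi p/q)+\frac\pi2\in2\pi\Z.
\]
At $x=s\sigma_0$, the function $2s\Theta(x/s)+2\pi px/q$ has value $2s\sin(\pi p/q)$ and derivative zero. By \eqref{eq:Sn},
\begin{equation}\label{eq:near1}
 |1-S_n|\le\frac Cs\bigl(1+|n-s\sigma_0|^2\bigr)
 \qquad\text{for }n\in q\Z,\quad|n-s\sigma_0|\le\sqrt s.
\end{equation}

\emph{The function on the circle.} We construct $v\ne0$, with frequencies as in \eqref{eq:near1}, such that
\begin{equation}\label{eq:vtest}
 \|\sqrt A\,v\|\le C\delta\|v\|,\qquad
 \Bigl(\sum_n|1-S_n|^2|v_n|^2\Bigr)^{1/2}\le C\delta^2\|v\|.
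\end{equation}

In case (b), let $K=s^{1/(m'+2)}$, so that $\delta^2=K^{-m'}=K^2/s$. Set
\[
 v(\omega)=\sum_{n\in q\Z}\rho\bigl((n-s\sigma_0)/K\bigr)e^{in(\omega-\omega_0)}.
\]
Then $\|v\|^2\asymp K$. Let $d(\omega)$ be the distance from $\omega$ to $\omega_0+(2\pi/q)\Z$. Poisson summation gives $|v|\le C_NK(1+Kd)^{-N}$ for every $N$. By periodicity, $A\le Cd^{m'}$. These bounds and \eqref{eq:near1} give \eqref{eq:vtest}.

In case (c), fix a nonzero smooth $2\pi/q$-periodic function $f$ with $Af=0$. Let $n_0\in q\Z$ be nearest to $s\sigma_0$. Let $v$ be the part of $e^{in_0\omega}f$ with frequencies $|n-s\sigma_0|\le\sqrt s$. The Fourier coefficients of $f$ decay rapidly, so \eqref{eq:vtest} holds with $\delta=s^{-1/2}$.

\emph{The function on the disk.} Let $\zeta(r)$ be smooth, equal to $1$ near $r=1$ and to $0$ for $r\le(1+|\sigma_0|)/2$. Define
\[
 u=Tv-\zeta(r)\sum_n\tfrac12(1-S_n)v_n\sqrt s\,H_n(sr)e^{in\theta}.
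\]
Since $\frac12(1-S_n)H_n(s)=J_n(s)$, we have $u=0$ at $r=1$. On the support of $\zeta$, Lemma~\ref{lem:bessel} gives $\sqrt s\,(|H_n(sr)|+|H_n'(sr)|)\le C$. Each $H_n(sr)e^{in\theta}$ solves the Helmholtz equation there. So \eqref{eq:vtest} implies
\[
 \|u-Tv\|\le C\delta^2\|v\|,\qquad\|(\Delta+s^2)u\|\le Cs\delta^2\|v\|.
\]
Apply Proposition~\ref{prop:forms} with $\eta=s^{-1/2}$, and recall that $X(\cdot,\sigma_0)\le A$. We obtain $\|u\|\asymp\|v\|$ and $\|\sqrt a\,u\|\le C\delta\|v\|$. Lemma~\ref{lem:test} gives $\|P(s)^{-1}\|\ge cs^{\beta-1}$. \qed

\section{The decay rates: proof of Theorem~\ref{thm:A}}

\subsection{Proof of Theorem~\ref{thm:A}}

\emph{Upper bounds.} Suppose that $\alpha$ is finite and different from $1$. Then either $m<\infty$ or $\alpha>1$, so Theorem~\ref{thm:B} applies with $\beta=\alpha$. If $\alpha=1$, it applies with every $\beta>1$. Lemma~\ref{lem:semigroup} gives (a) and the upper bounds in (b) and (c).

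\emph{Lower bounds.} We use the usual passage from resolvent growth to slow decay; compare \cite[Proposition~1.3]{BD}. Let $\beta>0$ and $s=s_i$ be as in Theorem~\ref{thm:C}. Choose $u\ne0$ with $\|P(s)u\|\le Cs^{1-\beta}\|u\|$, and put $U=(u,isu)$. Then $(is-\cA)U=(0,P(s)u)$, so
\[
 \|(is-\cA)U\|\le Cs^{-\beta}\|U\|,\qquad\|\cA U\|\le Cs\|U\|.
\]
Duhamel's formula gives $\|e^{t\cA}U-e^{ist}U\|\le Cts^{-\beta}\|U\|$.

For large $t$ we can choose $s_i\asymp t^{1/\beta}$ with $Cts_i^{-\beta}\le\frac12$, because $s_{i+1}/s_i\to1$. Then
\[
 \|e^{t\cA}\cA^{-1}\|\ge\frac{\|e^{t\cA}U\|}{\|\cA U\|}\ge ct^{-1/\beta}.
\]
The left side is nonincreasing in $t$, so this holds for all $t\ge1$.

In case (b), Theorem~\ref{thm:C} allows $\beta=\alpha$. In case (d), it allows arbitrarily large $\beta$. In case (c), it allows $\beta$ arbitrarily close to $1$. Finally, if a periodic orbit is disjoint from $\supp a$, then so are its small rotations, and Theorem~\ref{thm:C}(c) allows $\beta=1$. \qed

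\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:touch}]
The hypothesis says that $k\le1$, so $\alpha\le1$ and the upper bound follows from Theorem~\ref{thm:A}. For optimality, take $a$ positive at $(1,0)$ and supported in $\{x_1>\frac12\}$. The vertical diameter is disjoint from $\supp a$, so $\|e^{t\cA}\cA^{-1}\|\ge c/t$. The last assertion holds because $\alpha<\infty$ exactly when $k<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:analytic}]
A nonzero analytic $a$ has $k<\infty$. Each $A_{p/q}$ is analytic. By \eqref{eq:Anonzero}, none vanishes identically and only finitely many have zeros. Hence $m$ is finite and even. Theorem~\ref{thm:A}(a) or (b) applies, and in case (b) $\gamma=1/\alpha$ is in the stated set.

The damping $(1-|x|^2)^i$ has $k=i$ and $m=0$, so $\gamma=3/(2i)$. The damping $x_2^{2i}$ has $k=0$. The only orbit in its zero set is the horizontal diameter, and $A_{1/2}(\omega)$ is a positive multiple of $\cos^{2i}\omega$. Thus $m=2i$ and $\gamma=1+1/i$.
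\end{proof}

\section{Conclusion}

For smooth damping in the disk, the boundary order decides whether the decay is polynomial, and the boundary and orbit orders together give the exponent \eqref{eq:main}. When $2\le k<\infty$, the whispering gallery modes are always the slowest, and the rate is exactly $t^{-3/(2k)}$. When $k=0$, only the periodic orbits matter. When $k=1$, the two mechanisms compete: the boundary determines the rate for $m\le4$, and the orbits determine it for $m\ge4$.

\begin{thebibliography}{99}

\bibitem{Agmon} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) \textbf{2} (1975), 151--218.

\bibitem{AL} N. Anantharaman and M. L\'eautaud, \emph{Sharp polynomial decay rates for the damped wave equation on the torus}, with an appendix by S. Nonnenmacher, Anal. PDE \textbf{7} (2014), 159--214.

\bibitem{ALM} N. Anantharaman, M. L\'eautaud and F. Maci\`a, \emph{Wigner measures and observability for the Schr\"odinger equation on the disk}, Invent. Math. \textbf{206} (2016), 485--599.

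\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. \textbf{30} (1992), 1024--1065.

\bibitem{BD} C. J. K. Batty and T. Duyckaerts, \emph{Non-uniform stability for bounded semi-groups on Banach spaces}, J. Evol. Equ. \textbf{8} (2008), 765--780.

\bibitem{BT} A. Borichev and Y. Tomilov, \emph{Optimal polynomial decay of functions and operator semigroups}, Math. Ann. \textbf{347} (2010), 455--478.

\bibitem{BG} N. Burq and P. G\'erard, \emph{Stabilization of wave equations on the torus with rough dampings}, Pure Appl. Anal. \textbf{2} (2020), 627--658.

\bibitem{BH} N. Burq and M. Hitrik, \emph{Energy decay for damped wave equations on partially rectangular domains}, Math. Res. Lett. \textbf{14} (2007), 35--47.

\bibitem{BZ} N. Burq and C. Zuily, \emph{Laplace eigenfunctions and damped wave equation on product manifolds}, Appl. Math. Res. Express (2015), 296--310.

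\bibitem{DK} K. Datchev and P. Kleinhenz, \emph{Sharp polynomial decay rates for the damped wave equation with H\"older-like damping}, Proc. Amer. Math. Soc. \textbf{148} (2020), 3417--3425.

\bibitem{DKP} K. Datchev, P. Kleinhenz and A. Prouff, \emph{Geometry of wave damping on the torus}, arXiv:2509.05239.

\bibitem{Glaeser} G. Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier \textbf{13} (1963), 203--210.

\bibitem{Huang} F. L. Huang, \emph{Characteristic conditions for exponential stability of linear dynamical systems in Hilbert spaces}, Ann. Differential Equations \textbf{1} (1985), 43--56.

\bibitem{Ingham} A. E. Ingham, \emph{Some trigonometrical inequalities with applications to the theory of series}, Math. Z. \textbf{41} (1936), 367--379.

\bibitem{Jaffard} S. Jaffard, \emph{Contr\^ole interne exact des vibrations d'une plaque rectangulaire}, Portugal. Math. \textbf{47} (1990), 423--429.

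\bibitem{Kleinhenz} P. Kleinhenz, \emph{Sharp energy decay rates for the damped wave equation on the torus via non-polynomial derivative bound conditions}, arXiv:2502.09745.

\bibitem{Lagnese} J. Lagnese, \emph{Control of wave processes with distributed controls supported on a subregion}, SIAM J. Control Optim. \textbf{21} (1983), 68--85.

\bibitem{LL} M. L\'eautaud and N. Lerner, \emph{Energy decay for a locally undamped wave equation}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{26} (2017), 157--205.

\bibitem{Lebeau} G. Lebeau, \emph{\'Equation des ondes amorties}, in Algebraic and Geometric Methods in Mathematical Physics, Kluwer, 1996, 73--109.

\bibitem{Snyder} A. Snyder, \emph{Polynomial energy decay for polynomially unbounded damping on the disk}, arXiv:2611.41778.

\bibitem{Sun} C. Sun, \emph{Sharp decay rate for the damped wave equation with convex-shaped damping}, Int. Math. Res. Not. (2023), 5905--5973.

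\bibitem{Watson} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.

\end{thebibliography}

\end{document}
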